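\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{mainthm}[defn]{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal rays and the finite blocking conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed Riemannian manifold is called secure if the geodesics between any two of its points can be blocked by finitely many points. K. Burns and E. Gutkin, and J.-F. Lafont and B. Schmidt, conjectured that secure manifolds are flat. We prove the conjecture for all closed surfaces, where the sphere and the projective plane remained open. We also prove it in every dimension for metrics whose minimal geodesics have positive Liouville measure. This class contains all metrics without conjugate points and all metrics close to a flat one.
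\end{abstract}

\maketitle

\section{Introduction and main results}

We first fix the setting. Throughout, $M$ is a closed, connected, smooth Riemannian manifold of dimension $n\geq 2$. Its universal cover is $X$, with distance $d$ and deck group $\Gamma$. The geodesic with initial vector $v$ is $c_v$, the geodesic flow on the unit tangent bundle $SM$ is $\phi^t$, and $\lambda$ is the Liouville measure. A geodesic segment in $M$ is \emph{minimal} if its lifts to $X$ minimize length. We write
\[ \M := \{ v\in SM : \text{every segment of } c_v:\R\to M \text{ is minimal} \} \]
for the compact, invariant set of \emph{minimal geodesics}.

A \emph{connecting geodesic} of a pair $(x,y)\in M\times M$ is a unit speed geodesic $c:[0,L]\to M$ with $L>0$, $c(0)=x$ and $c(L)=y$. The pair is \emph{secure} if some finite subset of $M-\{x,y\}$ meets all of its connecting geodesics. The manifold is \emph{secure}, or has the \emph{finite blocking property}, if all pairs are secure. On a flat torus the midpoints of the connecting geodesics of a pair form a finite set, and in fact all closed flat manifolds are secure \cite{GS}. The converse is the finite blocking conjecture.

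\begin{conj}[Burns--Gutkin \cite{BuG}, Lafont--Schmidt \cite{LS}]\label{conj}
If $M$ is secure, then $M$ is flat.
\end{conj}

E. Gutkin and V. Schroeder \cite{GS} verified it for locally symmetric spaces, and M. Gerber and W.-K. Ku \cite{GK} showed that generic metrics are not secure. The two results closest to ours are the following. The first is proved by counting geodesics.

\begin{thm}[\cite{BuG}, \cite{LS}]\label{thm known 1}
A secure manifold of non-positive curvature is flat. A secure manifold without conjugate points is flat if the number of blocking points can be bounded independently of the pair.
\end{thm}

\begin{thm}[Bangert--Gutkin \cite{BaG}]\label{thm known 2}
A secure surface of positive genus is flat.
\end{thm}

Theorem \ref{thm known 2} rests on the description, due to H. M. Morse and G. A. Hedlund, of the minimal geodesics in a strip between two \emph{closed} minimal geodesics. There are no minimal geodesics on the sphere, and there are no such strips in higher dimensions. To our knowledge, the conjecture has been open for the two-sphere, and for $n\geq 3$ even for small perturbations of a flat torus.

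On surfaces of higher genus, J. P. Schr\"oder \cite{Sch} carried Morse's theory over from closed to \emph{recurrent} minimal geodesics. His argument has three steps. The amount by which a ray fails to be calibrated by a horofunction is monotone and bounded. Recurrence forces this defect to vanish. Cutting a corner then shows that no second ray with the same asymptotic direction can start on the geodesic. We observe that this mechanism works in every dimension for almost every minimal geodesic, and we combine it with an analysis of how blocking points move with $x$ and $y$. The outcome is the following.

\begin{mainthm}\label{main thm}
Let $M$ be secure. If $n=2$, or if $\lambda(\M)>0$, then $M$ is flat.
\end{mainthm}

In dimension at least three much less than security is needed.

\begin{thm}\label{thm high}
Let $n\geq 3$ and $\lambda(\M)>0$. Suppose that for almost every pair $(x,y)$ some finite subset of $M-\{x,y\}$ meets all minimal connecting geodesics. Then $M$ is flat.
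\end{thm}

We list the consequences. The first one completes Theorem \ref{thm known 2}.

\begin{cor}\label{cor surfaces}
A closed surface is secure if and only if it is flat. In particular, no Riemannian metric on $S^2$ or $\R P^2$ is secure.
\end{cor}

The second one contains both statements of Theorem \ref{thm known 1}.

\begin{cor}\label{cor ncp}
A closed manifold without conjugate points is secure if and only if it is flat.
\end{cor}

The third one is the local form of the conjecture.

\begin{cor}\label{cor local}
Every flat metric on a closed manifold has a $C^\infty$ neighborhood in which all secure metrics are flat.
\end{cor}

We add two remarks on the method and on its limits.

\begin{remark}
A point which blocks infinitely many geodesics from $x$ to $y$ depends smoothly on the pair, and its derivative provides a \emph{linear} map that sends the initial direction of each of these geodesics to its final direction. Schr\"oder's argument allows us to keep the initial direction fixed while $y$ varies and the length tends to infinity. The final directions then converge to the gradient of a horofunction. So we obtain many solutions of the eikonal equation whose gradient directions depend linearly on a parameter, and for $n\geq 3$ this forces constant curvature. On surfaces we use second derivatives of the blocking point instead, and minimal geodesics play no role.
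\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. It remains open for $n\geq 3$ and $\lambda(\M)=0$, and in particular for $n\geq 3$ and finite fundamental group.
\end{remark}

{\bf Structure of this paper.}
Section \ref{section basics} studies blocking points as functions of the endpoints and proves two local criteria for constant curvature. Section \ref{section main} contains the result on minimal rays and the proofs of Theorem \ref{thm high} and Main Theorem \ref{main thm}. The corollaries are derived in Subsection \ref{subsection cor}.

\section{Basics on blocking points and frames}\label{section basics}

We write $\la\cdot,\cdot\ra$ or $g$ for the metric, $\nabla$ for its Levi-Civita connection, and $R(Y,Z)=\nabla^2_{Y,Z}-\nabla^2_{Z,Y}$ for the curvature. We shall use the following fact without comment: two smooth maps which agree on a measurable set have the same Taylor series at each Lebesgue density point of that set.

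The first lemma uses the halving argument of \cite{BuG} and \cite{LS}.

\begin{lemma}\label{lemma finite}
If $M$ is secure, then for each $T>0$ every pair has only finitely many connecting geodesics of length at most $T$.
\end{lemma}

\begin{proof}
Otherwise, let $T_0$ be the infimum of the numbers $T$ for which some pair violates the claim. It is at least the injectivity radius, hence positive. Choose $T<2T_0$ and a pair $(x,y)$ with infinitely many connecting geodesics of length at most $T$. Infinitely many of them pass through one point $p\notin\{x,y\}$, which cuts each of them into two parts. One of the two parts has length at most $T/2<T_0$, and the pairs $(x,p)$, $(p,y)$ have only finitely many connecting geodesics that short. So infinitely many of our geodesics have the same first part, or the same last part. Then a single geodesic visits $y$, or $x$, infinitely often within time $T$, which is impossible.
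\end{proof}

\subsection{Blocking maps}\label{subsection blocking}

Consider the map $TM\to M\times M$ sending a vector $u\in T_xM$ to $(x,\exp_x u)$. We call a pair $(x,y)$ \emph{regular} if $x\neq y$ and if it is a regular value of this map. Then $x$ and $y$ are not conjugate along any connecting geodesic. By Sard's theorem, the non-regular pairs form a $\sigma$-compact null set, which is therefore also meagre.

Inverting the map near a regular point gives a smooth family of constant speed geodesics $c_{x,y}:[0,1]\to M$ from $x$ to $y$, where $(x,y)$ ranges over an open set. We call such a family a \emph{branch}, and we fix countably many branches which together contain all connecting geodesics of all regular pairs.

Suppose that two branches satisfy $c_{x,y}(s)=\tilde c_{x,y}(\tilde s)$ for some pair $(x,y)$ and some $s,\tilde s\in(0,1)$, with linearly independent velocities. Then $(s,\tilde s)$ is a non-degenerate critical point of the squared distance between the points of the two curves. By the implicit function theorem, there are smooth functions $s(\cdot),\tilde s(\cdot)$ of the pair whose graph contains all nearby crossings. We obtain a smooth map $z(x,y):=c_{x,y}(s(x,y))$, defined on an open subset of $M\times M$. By second countability, there is a countable family $\ZZ$ of such maps with the following property.

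\begin{itemize}
\item[(Z)] If two connecting geodesics of a regular pair $(x,y)$ pass through a point $p$ at interior times and with linearly independent velocities, then $p=z(x,y)$ for some $z\in\ZZ$.
\end{itemize}

Next, let $z\in\ZZ$ and suppose that $z(x,y)=c_{x,y}(t)$ for some branch, some pair and some $t\in(0,1)$. The nearest point projection onto a short arc of the branch gives a smooth function $t(\cdot)$ of the pair, whose graph contains all nearby solutions of this equation. Again, countably many such functions cover all solutions, for all $z\in \ZZ$ and all branches. We call the resulting sets
\[ \{ (x,y) : z(x,y)=c_{x,y}(t(x,y)) \} \]
\emph{incidence sets}. Each of them is closed in an open subset of $M\times M$.

\begin{defn}
A regular pair is \emph{typical} if it is a density point of every incidence set containing it.
\end{defn}

Almost every pair is typical. For $z\in\ZZ$ we write
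\[ A=\partial_xz:T_xM\to T_{z(x,y)}M, \qquad B=\partial_yz:T_yM\to T_{z(x,y)}M, \]
and $\nabla dz$ for the second covariant derivative of $z$, where $M\times M$ carries the product metric. If $A$ and $B$ are invertible, we put $\Theta:=B^{-1}A$.

\begin{lemma}\label{lemma blocking}
Let $(x,y)$ be typical and $z\in\ZZ$. Let $c:[0,L]\to M$ be a connecting geodesic with $c(t)=z(x,y)$, $0<t<L$, and put $v=\dot c(0)$, $w=\dot c(t)$, $v'=\dot c(L)$.
\begin{enumerate}
\item For every Jacobi field $J$ along $c$ we have $AJ(0)+BJ(L)-J(t)\in\R w$. In particular, $Av$ and $Bv'$ lie in $\R w$.
\item $\nabla dz(U,U')\in\R w$ for all $U,U'\in\R v\times\R v'$.
\item If $c$ is minimal, then $\ker A\subset\R v$ and $\ker B\subset\R v'$.
\item If $A$ and $B$ are invertible, then $v'=\pm\Theta v/|\Theta v|$. If in addition $M$ has constant negative curvature, then $L$ is bounded in terms of $A$, $B$ and the curvature.
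\end{enumerate}
\end{lemma}

\begin{proof}
Since the pair is typical, $z$ has the same $2$-jet at $(x,y)$ as a map $\zeta(x,y)=c_{x,y}(t(x,y))$ formed with a branch through $c$. The variation fields of the branch are exactly the Jacobi fields along $c$. Differentiating $\zeta$ gives (1), and the last statement in (1) follows by inserting tangential Jacobi fields.

Extend $c$ to $\R$. Along a geodesic $s\mapsto(c(as),c(L+a's))$ of $M\times M$, the branch consists of segments of $c$. So $\zeta$ maps this geodesic into $c$, and the acceleration of the image curve lies in $\R w$. Polarization gives (2).

For (3), let $u\in\ker A$, and let $u^\perp$ be its component orthogonal to $v$. Then $Au^\perp\in\R w$. The Jacobi field with $J(0)=u^\perp$ and $J(L)=0$ is orthogonal to $c$, so (1) gives $J(t)=0$. Since $c$ is minimal, $c(t)$ is not conjugate to $c(L)$. Hence $J=0$ and $u^\perp=0$. The argument for $B$ is symmetric.

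The first claim in (4) follows from (1). For the second one, normalize the curvature to $-1$. By (1), the maps induced by $A$ and $B$ on the quotients modulo $v$, $v'$ and $w$ are isometries multiplied by $\sinh(L-t)/\sinh L$ and $\sinh t/\sinh L$, respectively. Their inverses are induced by $A^{-1}$ and $B^{-1}$. Thus
\[ \frac{1}{\|A^{-1}\|\,\|B^{-1}\|}\leq\frac{\sinh(L-t)\sinh t}{\sinh^2L}\leq\frac{\cosh L-1}{2\sinh^2L}, \]
and the right hand side tends to zero as $L\to\infty$.
\end{proof}

\subsection{Normal frames}

By a \emph{frame} on an open set $O\subset M$ we mean a family of smooth vector fields $\xi_b$, indexed by an $n$-dimensional vector space, such that $b\mapsto\xi_b(y)$ is a linear isomorphism onto $T_yM$ for each $y\in O$. A frame determines a smooth tensor $S$ by
\[ \nabla_Y\xi_b=S(Y,\xi_b). \]
For $b\neq 0$, the unit field $V=\xi_b/|\xi_b|$ satisfies $\nabla_YV=S(Y,V)-\la S(Y,V),V\ra V$. Hence the endomorphism $\nabla V$ is symmetric at $y$ if and only if, with $\xi=\xi_b(y)$,
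\begin{equation}\label{eq cubic}
|\xi|^2\la S(Y,\xi),Z\ra-\la S(Y,\xi),\xi\ra\la\xi,Z\ra \quad\text{is symmetric in } Y,Z\in T_yM.
\end{equation}
This is a system of homogeneous cubic equations in $b$.

\begin{defn}
The frame is \emph{normal at $y$} if \eqref{eq cubic} holds for all $\xi\in T_yM$.
\end{defn}

Splitting $Y$ and $Z$ into components along and orthogonal to $\xi$, we see that normality means
\begin{equation}\label{eq normal}
S(\xi,\xi)\in\R\xi \qquad\text{and}\qquad \la S(Y,\xi),Z\ra=\la S(Z,\xi),Y\ra \quad\text{for } Y,Z\perp\xi,
\end{equation}
for all $\xi\neq 0$. For $n=2$ the second condition is empty. So a frame on a surface is normal everywhere if the trajectories of all $\xi_b$ are reparametrized geodesics.

\begin{lemma}\label{lemma algebra}
If the frame is normal at $y$, then there are covectors $\alpha,\beta$ at $y$ with
\begin{equation}\label{eq form}
S(Y,Z)=\alpha(Y)Z+\beta(Z)Y \qquad \forall Y,Z\in T_yM.
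\end{equation}
\end{lemma}

\begin{proof}
By the first condition in \eqref{eq normal}, $S(\xi,\xi)=\varphi(\xi)\xi$ for a covector $\varphi$. We identify vectors and covectors and define $2$-forms, depending linearly on $\xi$, by
\[ m_\xi(Y,Z):=\la S(Y,\xi),Z\ra-\la S(Z,\xi),Y\ra. \]
The second condition in \eqref{eq normal} says that $\xi\wedge m_\xi=0$. For an orthonormal basis $(e_i)$ we can thus write $m_{e_i}=\theta_i\wedge e_i$, and polarization gives $e_i\wedge e_j\wedge(\theta_i-\theta_j)=0$. So $\theta_i(e_l)$ takes the same value for all $i\neq l$. Call this value $\alpha(e_l)$. Then $m_\xi=\alpha\wedge\xi$ for all $\xi$.

Put $\beta:=\varphi-\alpha$, and let $S'$ be the difference of the two sides of \eqref{eq form}. The trilinear form $\la S'(Y,\xi),Z\ra$ is skew in $Y,\xi$ by the choice of $\beta$, and symmetric in $Y,Z$ by the choice of $\alpha$. Such a form vanishes.
\end{proof}

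The tensors of the form \eqref{eq form} constitute a smooth subbundle, and they determine $\alpha$ and $\beta$ uniquely. Projecting $S$ orthogonally onto this subbundle defines smooth $1$-forms $\alpha,\beta$ on $O$. At a density point of the set where the frame is normal, \eqref{eq form} holds together with its first derivative. Put $P:=\nabla\beta+\beta\otimes\beta$, where $(\nabla\beta)(Y,Z)=(\nabla_Y\beta)(Z)$. Differentiating $\nabla_Z\xi=\alpha(Z)\xi+\beta(\xi)Z$, we find for every field $\xi$ of the frame
\begin{align}
\nabla^2_{Y,Z}\xi&=(\nabla\alpha+\alpha\otimes\alpha)(Y,Z)\,\xi+\beta(\xi)\big(\alpha(Z)Y+\alpha(Y)Z\big)+P(Y,\xi)Z, \label{eq second}\\
R(Y,Z)\xi&=d\alpha(Y,Z)\,\xi+P(Y,\xi)Z-P(Z,\xi)Y. \label{eq curvature}
\end{align}

\begin{lemma}\label{lemma isotropic}
Let $n\geq 3$. At almost every point where a given frame is normal, all planes have the same sectional curvature.
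\end{lemma}

\begin{proof}
At a density point, \eqref{eq curvature} shows that $R(Z,Y)Y$ lies in the span of $Y$ and $Z$. For a unit vector $Y$, every vector in $Y^\perp$ is therefore an eigenvector of $R(\cdot,Y)Y$. So all planes containing $Y$ have the same curvature. Any two planes can be joined by a chain of planes in which consecutive members share a line, and the claim follows.
\end{proof}

On surfaces we need one more hypothesis. We call a vector field $\xi$ \emph{projective} if it is a Jacobi field along each geodesic up to a tangential term, that is, if $\nabla^2_{Y,Y}\xi+R(\xi,Y)Y\in\R Y$ for all $Y$. The velocity field of a family of local diffeomorphisms through the identity, which send geodesics to reparametrized geodesics, has this property.

\begin{lemma}\label{lemma surface frame}
Let $n=2$. If a frame on $O$ is normal everywhere and consists of projective fields, then the Gauss curvature $K$ satisfies $dK=0$ on $O$.
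\end{lemma}

\begin{proof}
We work locally, with an area form $\omega$. By \eqref{eq second} and projectivity, the symmetric part of $\nabla\alpha+\alpha\otimes\alpha+Kg$ vanishes. So there is a function $f$ with
\begin{equation}\label{eq alpha}
\nabla\alpha+\alpha\otimes\alpha+Kg=f\omega, \qquad d\alpha=2f\omega.
\end{equation}
In \eqref{eq curvature} we insert $R(Y,Z)\xi=K(\la Z,\xi\ra Y-\la Y,\xi\ra Z)$ and the two-dimensional identity $\omega(Y,Z)\xi=\omega(Y,\xi)Z-\omega(Z,\xi)Y$. Comparing the coefficients of $Z$, we get
\begin{equation}\label{eq beta}
\nabla\beta+\beta\otimes\beta+Kg=-2f\omega, \qquad d\beta=-4f\omega.
\end{equation}

Both are equations of the type $\nabla\eta+\eta\otimes\eta+Kg=h\omega$. We compute the integrability condition of such an equation, using indices for the components in a positive orthonormal basis. Differentiating and substituting the equation, we obtain
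\begin{align*}
(\nabla^2_{1,2}\eta-\nabla^2_{2,1}\eta)(e_1)&=K\eta_2+(dK)_2-(dh)_1-3h\eta_1,\\
(\nabla^2_{1,2}\eta-\nabla^2_{2,1}\eta)(e_2)&=-K\eta_1-(dK)_1-(dh)_2-3h\eta_2.
\end{align*}
By the Ricci identity the left hand sides equal $K\eta_2$ and $-K\eta_1$. Hence
\begin{equation}\label{eq integrability}
dh+3h\eta=(dK)_2\,e^1-(dK)_1\,e^2.
\end{equation}
The right hand side is the same for \eqref{eq alpha} and \eqref{eq beta}. Therefore $df+3f\alpha=-2\,df-6f\beta$, that is, $df=-f(\alpha+2\beta)$. Taking the exterior derivative gives
\[ 0=-df\wedge(\alpha+2\beta)-f(d\alpha+2\,d\beta)=6f^2\omega. \]
So $f=0$, and \eqref{eq integrability} yields $dK=0$.
\end{proof}

\section{The proof of the Main Theorem}\label{section main}

\subsection{Rays initiating from a minimal geodesic}

The next theorem is an almost everywhere version of Corollary 1.5 in \cite{Sch}, valid in all dimensions. The bounded defect and the corner cutting are those of Lemma 3.11 and Theorem 3.10 there. The recurrence of a single geodesic is replaced by the invariance of a measure.

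\begin{thm}\label{thm rays}
Let $\mu$ be a finite, $\phi^t$-invariant Borel measure on $\M$. Then $\mu$-almost every $v\in\M$, lifted to $SX$, has the following property. If $q_k\in X$ satisfy $\sup_{k\in\N} d(q_k,c_v(k))<\infty$, and if $v_k$ is the initial vector of any minimal segment from $c_v(0)$ to $q_k$, then $v_k\to v$.
\end{thm}

\begin{proof}
Fix $r\in\N$. For $v\in\M$, lifted to $SX$, and $k\in\N$ we consider the defect
\[ \delta_k(v):=\max\big\{1+d(c_v(0),q)-d(c_v(-1),q) : d(q,c_v(k))\leq r\big\}\geq 0. \]
It does not depend on the lift and is continuous in $v$. We have $\delta_k(\phi^{-k}v)=\max_{q\in Q}e_k(q)$, where $Q$ is the closed $r$-ball around $c_v(0)$ and
\[ e_k(q):=1+d(c_v(-k),q)-d(c_v(-k-1),q)\geq 0. \]
Since $c_v$ is minimal, we have $d(c_v(-N),q)\geq N-r$ for $q\in Q$. So the total defect is bounded:
\[ \sum_{k=0}^{N-1}e_k(q)=N+d(c_v(0),q)-d(c_v(-N),q)\leq 2r. \]

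Let $\e>0$. By compactness of $M$, the ball $Q$ contains an $\e/4$-dense subset whose cardinality is at most some number $C=C(r,\e)$. Each $e_k$ is $2$-Lipschitz. If $\delta_k(\phi^{-k}v)>\e$, then $e_k>\e/2$ at a point of this subset. For a given $v$ this happens for at most $4rC/\e$ values of $k$. By the invariance of $\mu$,
\[ \sum_k\mu\{v:\delta_k(v)>\e\}=\sum_k\mu\{v:\delta_k(\phi^{-k}v)>\e\}\leq\frac{4rC}{\e}\,\mu(\M)<\infty. \]
The Borel--Cantelli lemma shows that almost every $v$ satisfies $\delta_k(v)\to 0$, for all $r\in\N$.

Take such a $v$, and let $q_k,v_k$ be as in the statement. For large $k$,
\[ d(c_v(-1),q_k)\leq d(c_v(-1),c_{v_k}(1))+d(c_v(0),q_k)-1. \]
For $r$ large enough this gives $2-d(c_v(-1),c_{v_k}(1))\leq\delta_k(v)\to 0$. If $u$ is a limit point of $(v_k)$, then the curve formed by $c_v|_{[-1,0]}$ and $c_u|_{[0,1]}$ is minimal. It therefore has no corner, so $u=v$.
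\end{proof}

\subsection{Dimension at least three}

\begin{proof}[Proof of Theorem \ref{thm high}]
We apply Theorem \ref{thm rays} to $\lambda|_\M$. By Fubini's theorem we can fix a point $x\in M$ with two properties.
\begin{itemize}
\item There is a measurable set $W\subset S_xM\cap\M$ of positive measure whose elements satisfy the conclusion of Theorem \ref{thm rays}.
\item For almost every $y$, the pair $(x,y)$ is typical and its minimal connecting geodesics are blocked by a finite subset of $M-\{x,y\}$.
\end{itemize}
For $z\in\ZZ$, let $O_z$ be the open set of all $y$ such that $z$ is defined at $(x,y)$ and $A,B$ are invertible there. On $O_z$ we have the frame
\[ \xi^z_v(y):=\Theta(x,y)v, \qquad v\in T_xM. \]

\emph{Step 1: excluding loops.} Consider the geodesic loops at $x$ whose lift is the only minimal segment between its endpoints. There are countably many, so the complete geodesics containing them form a null set $N\subset M$. A proper subsegment of a minimal segment is the only minimal segment between its endpoints. Hence for $y\notin N$ no minimal connecting geodesic of $(x,y)$ returns to $x$.

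Let $c,\tilde c$ be two such geodesics with $\dot c(t)=\dot{\tilde c}(\tilde t)$ for some $t,\tilde t>0$. If $t<\tilde t$, then $\tilde c(\tilde t-t)=x$, which was excluded, and likewise for $\tilde t<t$. So $t=\tilde t$ and $\dot c(0)=\dot{\tilde c}(0)$. Thus, for $y\notin N$, minimal connecting geodesics with different initial vectors have different velocity vectors at all common points.

\emph{Step 2: horofunctions.} Fix $v\in W$, and lift $x$ and $v$ to $\tilde x\in X$ and $S_{\tilde x}X$. Choose $\tau_k\in\Gamma$ with $d(\tau_k\tilde x,c_v(k))\leq\diam M$. Along a subsequence, the functions
\[ d(\tau_k^{-1}\tilde x,\cdot)-d(\tau_k^{-1}\tilde x,\tilde x) \]
converge locally uniformly to a $1$-Lipschitz horofunction $h:X\to\R$. By the Hessian comparison theorem, $h$ is locally semiconcave. We claim that for almost every $\tilde y\in X$, with projection $y\in M$, there is $z\in\ZZ$ such that $y\in O_z$ and
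\begin{equation}\label{eq gradient}
\grad h(\tilde y)=\pm\,\xi^z_v(y)/|\xi^z_v(y)|,
\end{equation}
where we identify $T_{\tilde y}X$ with $T_yM$.

We may assume that $h$ is differentiable at $\tilde y$, that $(x,y)$ has the second property above, and that $y$ lies neither in $N$ nor on the geodesic $c_v$. Let $c_k$ be the projection to $M$ of a minimal segment from $\tilde x$ to $\tau_k\tilde y$, with initial vector $v_k$ and final vector $v_k'$. By Theorem \ref{thm rays} we have $v_k\to v$. Any limit point of $(v_k')$ is the final vector of a unit segment ending at $\tilde y$ along which $h$ increases with slope one. Hence $v_k'\to\grad h(\tilde y)$.

Since $y$ does not lie on $c_v$, we have $v_k\neq v$. Passing to a subsequence, we can assume that the $v_k$ are pairwise different and that all $c_k$ pass through one point $p\notin\{x,y\}$. By Step 1, the velocities at $p$ are pairwise different, and so are the $v_k'$. Among three different unit vectors, two are linearly independent. So (Z) gives $z\in\ZZ$ with $p=z(x,y)$, and Lemma \ref{lemma blocking} (3) shows that $A$ and $B$ are invertible. By Lemma \ref{lemma blocking} (4) we have $v_k'=\pm\Theta v_k/|\Theta v_k|$, and \eqref{eq gradient} follows in the limit.

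\emph{Step 3: normal frames.} By Alexandrov's theorem \cite[Theorem 14.1]{Vil}, $\grad h$ is differentiable almost everywhere, with symmetric derivative. For fixed $z$ and a fixed sign, the right hand side of \eqref{eq gradient} is a smooth vector field. At almost every point of the set where \eqref{eq gradient} holds, its covariant derivative agrees with that of $\grad h$ and is thus symmetric. Consider the Borel sets
\[ E_z:=\{(v,y)\in S_xM\times O_z : \text{the frame $\xi^z$ satisfies \eqref{eq cubic} at $y$ with } \xi=\xi^z_v(y)\}. \]
As $\ZZ$ is countable, we have shown that for each $v\in W$ and almost every $y\in M$ the pair $(v,y)$ lies in some $E_z$. By Fubini's theorem, for almost every $y$ there is $z\in\ZZ$ such that $\{v:(v,y)\in E_z\}$ has positive measure in $S_xM$. A homogeneous polynomial which vanishes on such a set vanishes identically. So almost every point of $M$ is a point where one of the countably many frames $\xi^z$ is normal.

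\emph{Step 4: conclusion.} By Lemma \ref{lemma isotropic}, the sectional curvature is independent of the plane at almost every point, and by continuity at every point. By Schur's theorem it is constant. It is not positive, because $\M\neq\emptyset$. In Step 2 we found arbitrarily long connecting geodesics of one typical pair through a point $z(x,y)$ at which $A$ and $B$ are invertible. So the curvature is not negative either, by Lemma \ref{lemma blocking} (4).
\end{proof}

\subsection{Surfaces}

For $n\geq 3$, Main Theorem \ref{main thm} is contained in Theorem \ref{thm high}. It remains to treat surfaces.

\begin{proof}[Proof of Main Theorem \ref{main thm} for $n=2$]
Let $M$ be a secure surface.

\emph{Step 1: generic pairs.} Consider the pairs $(x,y)$ which lie on a complete geodesic that visits $x$ at two different times. They form a $\sigma$-compact set. By Lemma \ref{lemma finite} there are only countably many geodesic loops at each $x$, so this set is null by Fubini's theorem, and hence meagre. The same holds with the roles of $x$ and $y$ exchanged. For a pair outside these two sets, different connecting geodesics lie on different complete geodesics. They therefore have linearly independent velocities at all common points.

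For $z\in\ZZ$, let $F_z$ be the set of pairs at which $A$ and $B$ are invertible and
\begin{equation}\label{eq two cubics}
\nabla dz\big((v,0),(v,0)\big)\wedge Av=0, \qquad \nabla dz\big((v,0),(0,\Theta v)\big)\wedge Av=0
\end{equation}
for all $v\in T_xM$. The incidence sets, the sets $F_z$, and the sets $\{A=0\}$, $\{B=0\}$ for $z\in\ZZ$ form a countable family, and each member is closed in an open subset of $M\times M$. We call a pair \emph{generic} if it is regular, lies outside the two meagre sets above, and is an interior point of every member of this family that contains it. Generic pairs are typical, and they are dense by Baire's theorem. We fix a generic pair $(x,y)$ and show that $dK=0$ at $x$.

\emph{Step 2: a blocking map with invertible partial derivatives.} By a theorem of J.-P. Serre \cite{Ser}, any two points of a closed Riemannian manifold have infinitely many connecting geodesics. By security, infinitely many connecting geodesics $c_k$ of $(x,y)$ pass through one point $p\notin\{x,y\}$. Let $v_k,w_k,v_k'$ be their velocities at $x,p,y$. Each of these three sequences consists of pairwise linearly independent vectors. By (Z) we have $p=z(x,y)$ for some $z\in\ZZ$.

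By Lemma \ref{lemma blocking} (1), $Av_k\in\R w_k$ for all $k$. At most one $v_k$ can lie in a given line, and the same is true for the $w_k$. So $A$ does not have rank one. Suppose that $A=0$. By genericity $A$ vanishes near $(x,y)$, so $z(x',y)=p$ for all $x'$ near $x$. Again by genericity, the geodesics $c_{x',y}$ in a branch through $c_1$ pass through $z(x',y)=p$. Their final directions at $y$ fill an open set, because $x$ and $y$ are not conjugate. Thus $(p,y)$ has infinitely many connecting geodesics of bounded length, contrary to Lemma \ref{lemma finite}. Hence $A$ is invertible, and by symmetry so is $B$.

By Lemma \ref{lemma blocking} (2) and (4), the equations \eqref{eq two cubics} hold for all $v=v_k$. They are cubic in $v$ and hold on infinitely many lines in a plane, so they hold for all $v$. Thus $(x,y)\in F_z$, and by genericity $F_z$ contains a neighborhood $U\times U'$ of $(x,y)$.

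\emph{Step 3: a normal frame of projective fields.} For $y'\in U'$, the map $\psi_{y'}:=z(\cdot,y')$ is a local diffeomorphism on $U$. By the first equation in \eqref{eq two cubics}, it sends geodesics to reparametrized geodesics, and then so do its local inverses. We define a frame on $U$ by
\[ \xi_b(x'):=\Theta(x',y)^{-1}b=A(x',y)^{-1}B(x',y)b, \qquad b\in T_yM. \]
The field $\xi_b$ is locally the velocity at $s=0$ of the family $\psi_y^{-1}\circ\psi_{\exp(sb)}$, so it is projective.

Let $\sigma$ be a trajectory of $\xi_b$, $b\neq 0$. The curve $\psi_y\circ\sigma$ has velocity $A\dot\sigma=B(\sigma,y)b$. Its acceleration is therefore $\nabla dz((\dot\sigma,0),(0,b))$, where $b=\Theta\dot\sigma$. By the second equation in \eqref{eq two cubics}, the acceleration is parallel to the velocity. So $\psi_y\circ\sigma$ is a reparametrized geodesic, and hence so is $\sigma$. The frame is thus normal everywhere on $U$, and Lemma \ref{lemma surface frame} gives $dK=0$ at $x$.

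\emph{Step 4: conclusion.} Since generic pairs are dense, $K$ is constant. If $K>0$, then all geodesics are closed with a common period, which contradicts Lemma \ref{lemma finite}. By the same lemma, the lengths of the geodesics $c_k$ in Step 2 are unbounded. So $K<0$ is excluded by Lemma \ref{lemma blocking} (4), and $M$ is flat.
\end{proof}

\subsection{The proofs of the corollaries}\label{subsection cor}

\begin{proof}[Proof of Corollary \ref{cor surfaces}]
Flat manifolds are sec<br>ure by \cite{GS}, and secure surfaces are flat by Main Theorem \ref{main thm}. By the Gauss--Bonnet theorem, $S^2$ and $\R P^2$ carry no flat metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor ncp}]
In the absence of conjugate points, any two points of $X$ are joined by a unique geodesic. Hence $\M=SM$, and Main Theorem \ref{main thm} applies. The converse is again \cite{GS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor local}]
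It suffices to show that $\lambda(\M)>0$ for all metrics near a flat one. This property is unchanged under finite coverings, so by Bieberbach's theorem we may assume that $M$ is a torus. The Hamiltonian $\frac12|p|^2$ of the flat metric is integrable and non-degenerate. By the KAM theorem \cite{Po}, for every sufficiently $C^\infty$-close metric there is a subset of $T^*M$ of positive measure, away from the zero section, which is filled by invariant Lagrangian tori $C^1$-close to the unperturbed ones.

Each of these tori is the graph of a closed $1$-form of constant, non-zero norm. After normalization, this form lifts to the differential of a $1$-Lipschitz function on $X$ which increases with slope one along the geodesics of the torus. These geodesics are therefore minimal. Rescaling their velocities to unit length, we obtain $\lambda(\M)>0$.
\end{proof}

\end{document}
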